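\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title{Generic singularities of the Gauss curvature flow\\ below the affine exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ecc}{{\rm ecc}\,}
\newcommand{\diam}{{\rm diam}\,}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theo}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{problem}[lemma]{PROBLEM}

\begin{document}

\maketitle

\begin{abstract}
For $n\geq 2$ and $0<\alpha<\frac1{n+1}$, we prove that the flow by the $\alpha$th power of the Gauss curvature in $\R^n$ develops a Type II singularity, with isoperimetric ratio tending to infinity, for an open and dense set of convex initial bodies. This was known for curves and conjectured in higher dimensions. The codimension of the exceptional set is $\frac{n(n+1)}2-1$, and this value is optimal. We also prove the generic statement for even anisotropic speeds among $o$-symmetric bodies, and show that it fails for general anisotropic speeds.
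\end{abstract}

\noindent {\bf MSC classes:} 53E10 (35K96, 52A20)

\section{Introduction}
\label{secIntro}

Firey \cite{Fir74} modelled a tumbling stone by a convex body whose boundary moves inwards with speed equal to its Gauss curvature $G$, and asked about the final shape. The same question makes sense for the speed $G^\alpha$ with any $\alpha>0$. By Tso \cite{Tso85} and Chow \cite{Cho85}, a smooth, positively curved convex body in $\R^n$ shrinks to a point in finite time. If $\alpha>\frac1{n+1}$, then the rescaled bodies tend to a ball, as the outcome of a long line of work including Andrews \cite{And99,And03}, Guan, Ni \cite{GuN17}, Andrews, Guan, Ni \cite{AGN16} and Brendle, Choi, Daskalopoulos \cite{BCD17}. At the affine exponent $\alpha=\frac1{n+1}$, they tend to an ellipsoid by Andrews \cite{And96}.

Much less is known if $0<\alpha<\frac1{n+1}$. The ball is then unstable, and for small $\alpha$ there are other self-similar solutions (see Andrews \cite{And00,And03}). For $n\geq 3$, these have not been classified in general, although Liu, Lu \cite{LiL} and Rajpal \cite{Raj} have recently shown that the ball is the only one if $\alpha$ is close to $\frac1{n+1}$. For curves, Andrews \cite{And02} proved that a generic solution approaches no self-similar solution at all. The same behaviour has been conjectured in higher dimensions: a generic closed solution should develop a Type II singularity. B.~Choi, K.~Choi, Kim \cite{CCK} record this conjecture for surfaces in $\R^3$, where it motivates their classification of translating solitons. In this paper, we prove the conjecture in every dimension and for every $\alpha\in(0,\frac1{n+1})$ (cf. Theorem~\ref{generic}).

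We need some notation to state the results; details are given in Section~\ref{secBasics}. We write $\KK^n$ for the space of convex bodies in $\R^n$ with the Hausdorff metric, and $\KK^n_+$ for the bodies with $C^\infty$ boundary of positive curvature. A body $K\in\KK^n_+$ is identified with its support function $u=h_K|_{S^{n-1}}$, so $\KK^n_+$ is an open subset of $C^\infty(S^{n-1})$ and carries the $C^\infty$ topology. Throughout,
$$
n\geq 2,\qquad 0<\alpha<\frac1{n+1},\qquad \beta=\frac1{1+(n-1)\alpha},\qquad p=1-\frac1\alpha<-n,
$$
and $f\in C^\infty(S^{n-1})$ is positive. We consider the flow
\begin{equation}
\label{flow}
\partial_t u=-\big(f\,G(u)\big)^\alpha,\qquad G(u)=\det(\nabla^2u+u\,I)^{-1},
\end{equation}
whose isotropic case $f\equiv1$ is the flow discussed above. Any $K\in\KK^n$ is the initial value of a unique solution $K(t)$, $0\leq t<T_K$, which shrinks to a point $z_K$. The bodies $((T-t)/\beta)^\beta M$ form a solution if and only if $u=h_M|_{S^{n-1}}$ solves the $L_p$ Minkowski problem
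\begin{equation}
\label{shrinker}
u^{1-p}\det(\nabla^2u+u\,I)=f.
\end{equation}
We call a positive solution $u\in\KK^n_+$ of \eqref{shrinker} a \emph{shrinker}. We say that $K$ is of \emph{Type I} if the curvature blows up no faster than for a shrinker; that is,
$$
\limsup_{t\to T_K}\,(T_K-t)^{(n-1)\beta}\max_{\partial K(t)}G<\infty,
$$
and of \emph{Type II} otherwise. Finally, $r(K)$ is the inradius of $K$, and $\ecc K=\diam K/r(K)$. Along a family of convex bodies, $\ecc K$ tends to infinity if and only if the isoperimetric ratio does.

\begin{theo}[Andrews \cite{And02}]
\label{planar}
If $n=2$, $0<\alpha<\frac13$ and $f\equiv 1$, then the isoperimetric ratio of $K(t)$ tends to infinity for a generic initial body $K$.
\end{theo}

Our main result extends Theorem~\ref{planar} to all dimensions, and bounds the size of the exceptional set in terms of
$$
N=\frac{n(n+1)}2-1.
$$

\begin{theo}
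\label{generic}
Let $n\geq2$, $0<\alpha<\frac1{n+1}$ and $f\equiv1$.
\begin{description}
\item{(i)} The bodies of Type II are open and dense both in $\KK^n$ and in $\KK^n_+$, and for each of them, $\ecc K(t)\to\infty$ as $t\to T_K$.
\item{(ii)} Let $m<N$, let $u_s\in\KK^n_+$ depend smoothly on $s\in[0,1]^m$, and let $\mathcal U$ be the set of all $w\in C^\infty(S^{n-1})$ such that $u_s+w\in\KK^n_+$ for every $s$. Then for $w$ in an open dense subset of $\mathcal U$, every member of the family $u_s+w$ is of Type II.
\end{description}
\end{theo}

Part (ii) says that the bodies of Type I have codimension at least $N$. The next statement shows that $N$ is optimal for every $\alpha$.

\begin{theo}
\label{optimal}
For any $f$, every $K\in\KK^n$ has an ${\rm SL}(n)$ image of Type I. In addition, there is a smooth family in $\KK^n_+$, parametrized by $[0,1]^N$, such that every continuous family uniformly close enough to it in the Hausdorff metric contains a body of Type I.
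\end{theo}

For anisotropic speeds, the answer depends on symmetry. Anisotropic flows of curves are also studied in \cite{And02}, and we regard the following result as new only for $n\geq3$.

\begin{theo}
\label{anisotropic}
Let $n\geq 2$ and $0<\alpha<\frac1{n+1}$.
\begin{description}
\item{(i)} If $f$ is even, then the bodies of Type II are open and dense among the $o$-symmetric bodies, both in $\KK^n$ and in $\KK^n_+$.
\item{(ii)} There exists a positive $f\in C^\infty(S^{n-1})$ for which a non-empty open subset of $\KK^n$ consists of bodies of Type I.
\end{description}
\end{theo}

These theorems rest on the following dichotomy, which contains a uniform $C^0$ estimate for the solutions of Type I.

\begin{theo}
\label{dichotomy}
There exist $\Gamma>1$ and $\delta>0$ depending on $n$, $\alpha$ and $f$ such that each $K\in\KK^n$ satisfies exactly one of the following, where $T=T_K$.
\begin{description}
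\item{(a)} $K$ is of Type I, $\ecc K(t)\leq\Gamma$ for $t\in[0,T)$, and $((T-t)/\beta)^{-\beta}(K(t)-z_K)$ tends to a shrinker in $C^\infty$ as $t\to T$.
\item{(b)} $K$ is of Type II, there exists $c>0$ such that
$$
\ecc K(t)\geq c\,(T-t)^{-\delta}\mbox{ \ and \ } r(K(t))\leq c^{-1}(T-t)^{\beta+\delta}\mbox{ \ for $t\in[0,T)$},
$$
and $\limsup_{t\to T}(T-t)^{(n-1)\beta+\delta}\max_{\partial K(t)}G=\infty$.
\end{description}
The bodies satisfying (b) form an open subset of $\KK^n$.
\end{theo}
\noindent{\bf Remarks.}
\begin{itemize}
\item In particular, any body with $\ecc K>\Gamma$ is of Type II.
\item By Blaschke's rolling theorem, the maximum of the principal curvatures of $\partial K(t)$ is at least $1/r(K(t))$. Hence defining the two types through the second fundamental form gives the same two classes.
\end{itemize}

We do not determine the asymptotic shape in case (b), and we propose the following question.

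\begin{problem}
For $n\geq3$ and $f\equiv1$, does a generic solution become thin in exactly one direction, and does it converge after affine normalization?
\end{problem}

The key step towards Theorem~\ref{dichotomy} adapts the affine blow-up by which B\"or\"oczky, Chen, Liu, Saroglou \cite{BCLS} obtain $C^0$ estimates for the $L_p$ dual Minkowski problem with $-1<p<1$ (see also Chen, Feng, Liu \cite{CFL22} and B\"or\"oczky, Saroglou \cite{BoS24}). They normalize a degenerating sequence of solutions by linear maps, follow the cone volume measure, and arrive at limiting data that only see a proper subspace and admit no solution. We apply this idea for $p<-n$ to bodies that merely \emph{almost} solve \eqref{shrinker}, and conclude that an eccentric body produces entropy at a definite rate. The limiting problem is excluded by an identity of Kazdan--Warner type in the spirit of Chou, Wang \cite{ChW06}.

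The other ingredients have the following origins. The entropy and its monotonicity come from Andrews \cite{And97}, Guan, Ni \cite{GuN17}, Andrews, Guan, Ni \cite{AGN16} and B\"or\"oczky, Guan \cite{BoG25}. The plan of deducing genericity from the instability of all shrinkers is that of Andrews \cite{And02}, and invariant cones are a classical tool for this; compare Colding, Minicozzi \cite{CoM19} for the mean curvature flow. We obtain the instability, without classifying the shrinkers, from a convexity property along affine orbits if $f\equiv1$, and from an inequality of E.~Milman \cite{Mil24} in the even case. The topological argument for Theorem~\ref{optimal} is a variant of the one by Guang, Li, Wang \cite{GLW}.

The paper is organized as follows. Section~\ref{secBasics} collects the known properties of the flow. The estimate for eccentric bodies is proved in Section~\ref{secEstimate}, and Theorem~\ref{dichotomy} in Section~\ref{secDichotomy}. Section~\ref{secInstability} studies the solutions that converge to shrinkers, which leads to Theorems~\ref{generic} and \ref{anisotropic}~(i) in Section~\ref{secGeneric}. Theorems~\ref{optimal} and \ref{anisotropic}~(ii) are proved in Section~\ref{secOptimal}.

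\section{Notation and basic properties of the flow}
\label{secBasics}

Our reference for convexity is Schneider \cite{Sch14}. We write $o$ for the origin, $B^n$ for the unit ball, $|K|$ for volume, $K^\circ$ for the polar body and $S_K$ for the surface area measure. If $o\in{\rm int}\,K$, then $dV_K=\frac1n h_K\,dS_K$ is the cone volume measure, and $\overline V_K=V_K/|K|$ is a probability measure on $S^{n-1}$ that depends weakly continuously on $K$. For a positive definite matrix $\Psi$, let $\pi_\Psi(x)=\Psi x/\|\Psi x\|$. This homeomorphism of $S^{n-1}$ sends the normals of $\Psi K$ to the corresponding normals of $K$, and so
\begin{equation}
\label{equivariance}
(\pi_\Psi)_*\overline V_{\Psi K}=\overline V_K.
\end{equation}
The notation $a\preceq b$ means that $a\leq Cb$ for a constant $C$ depending only on $n$, $\alpha$ and $f$, and $a\approx b$ means that $a\preceq b\preceq a$. We set
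$$
\gamma=-n-p=\frac1\alpha-n-1>0.
$$

If $K(t)$ solves \eqref{flow}, then so do its translates and $\lambda K(\lambda^{-1/\beta}t)$ for $\lambda>0$. The \emph{rescaled solution} is $e^\tau(K(t)-z_K)$, where $T_K-t=\beta e^{-\tau/\beta}$. Its support function satisfies
\begin{equation}
\label{rescaled}
\partial_\tau u=u-\big(f\,G(u)\big)^\alpha,
\end{equation}
and the stationary solutions of \eqref{rescaled} are the shrinkers. If $T_K=\beta$ and $z_K=o$, then the rescaled solution starts from $K$ at $\tau=0$.

In the following theorem, (i) and (ii) are proved in \cite{And00} for all $\alpha\leq\frac1{n-1}$, and (iii) is proved in \cite{And97} by the method of Simon \cite{Sim83}.

\begin{theo}[Andrews]
\label{Andrews}
\mbox{ }
\begin{description}
\item{(i)} For $K\in\KK^n$, there is a unique smooth solution $K(t)\in\KK^n_+$, $0<t<T_K$, of \eqref{flow} that tends to $K$ in the Hausdorff metric as $t\to0$ and to a point $z_K$ as $t\to T_K$.
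\item{(ii)} For $0<a<b$, there exists $t_0>0$ such that for each $t\in(0,t_0]$, the bodies $K(t)$ with $aB^n\subset K\subset bB^n$ lie in a compact subset of $\KK^n_+$.
\item{(iii)} If for large $\tau$ the rescaled solution stays in a compact subset of $\{u\in\KK^n_+:\,u>0\}$, then it converges in $C^\infty$ to a shrinker.
\end{description}
\end{theo}

By standard parabolic theory, a solution starting in $\KK^n_+$ is smooth up to $t=0$, and on compact time intervals it depends continuously on its initial value in $C^\infty$.

The flow preserves inclusions by the comparison principle. Hence if $\lambda^{-1}K\subset K'\subset\lambda K$, then
$$
\lambda^{-1}K(\lambda^{1/\beta}t)\subset K'(t)\subset\lambda K(\lambda^{-1/\beta}t)
$$
as long as these bodies are defined. It follows that $T_K$ is continuous on $\KK^n$, and that
\begin{equation}
\label{continuity}
(K,s)\mapsto K(sT_K)\mbox{ \ is a continuous map }\KK^n\times[0,1)\to\KK^n.
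\end{equation}

\begin{lemma}
\label{lifespan}
Any $K\in\KK^n$ satisfies
$$
r(K)^{1/\beta}(\ecc K)^{2\alpha}\preceq T_K\preceq(\diam K)^{1/\beta}(\ecc K)^{-2\alpha}.
$$
\end{lemma}
\begin{proof}
By John's theorem and comparison, we may assume that $K$ is a centered ellipsoid $E$ with half axes $r_1\leq\ldots\leq r_n$. Then $G=h_E^{n+1}(r_1\cdots r_n)^{-2}$, and so
$$
\phi=\frac{(fG)^\alpha}{h_E}\approx h_E^{-\alpha\gamma}(r_1\cdots r_n)^{-2\alpha}.
$$
The family $(1-\kappa t/\beta)^\beta E$ is an outer barrier if $\kappa=\min\phi$, and an inner barrier if $\kappa=\max\phi$. Therefore
$$
r_1^{\alpha\gamma}(r_1\cdots r_n)^{2\alpha}\preceq T_E\preceq r_n^{\alpha\gamma}(r_1\cdots r_n)^{2\alpha}.
$$
We conclude using $\alpha\gamma+2n\alpha=1/\beta$ and $r_1^{n-1}r_n\leq r_1\cdots r_n\leq r_1r_n^{n-1}$.
\end{proof}

\section{The basic estimate for eccentric convex bodies}
\label{secEstimate}

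Let $F(x)=f(x/\|x\|)\,\|x\|^\gamma$ and $F(o)=0$, so $F$ is continuous on $\R^n$. For $K\in\KK^n$ and $z\in{\rm int}\,K$, polar coordinates give
\begin{equation}
\label{Idef}
I(K,z):=\int_{S^{n-1}}f\,h_{K-z}^p\,d\HH^{n-1}=|p|\int_{(K-z)^\circ}F\,dx.
\end{equation}
The first integral shows that $I(K,\cdot)$ is strictly convex. The second shows that it tends to infinity at $\partial K$, because $|(K-z)^\circ|$ does. Its unique minimizer $e_K$ is the \emph{entropy point}, and the \emph{entropy} of $K$ is
$$
J(K)=|K|^{|p|/n}\,I(K,e_K).
$$
It is invariant under translations and dilations. It is also continuous on $\KK^n$, since $I(K,e_K)$ is translation invariant, homogeneous, and decreasing with respect to inclusion.

\begin{lemma}
\label{shape}
If $e_K=o$, then there is a centered ellipsoid $E$ with $E\subset K\subset CE$, where $C\preceq1$. In addition, any $K\in\KK^n$ satisfies
\begin{equation}
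\label{J-ecc}
(\ecc K)^{\gamma/n}\preceq J(K)\preceq(\ecc K)^{\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
A convex body $M$ of diameter $D$ contains a point $a$ with $\|a\|\geq D/2$, and then $\|x\|\geq D/4$ on $a+\frac14(M-a)$. Thus
\begin{equation}
\label{Fmass}
\int_MF\,dx\succeq|M|\,D^\gamma,\mbox{ \ and \ }\int_MF\,dx\approx|M|\,D^\gamma\mbox{ if }o\in M.
\end{equation}
Let $e_K=o$ and $M=K^\circ$. In polar coordinates, the vanishing of the gradient of $I(K,\cdot)$ at $o$ reads $\int_MxF(x)\,dx=o$. Let $\ell$ be a linear function with $\max_M\ell=\ell(a)=1$, where $a\in M$, and $\min_M\ell=-\eta$. If $\eta\leq\frac12$, then $\ell\geq\frac14$ on $M'=\frac12(a+M)\subset M$, and hence
$$
0=\int_M\ell F\,dx\geq\frac14\int_{M'}F\,dx-\eta\int_MF\,dx.
$$
Now \eqref{Fmass} yields $\eta\succeq1$. As $\ell$ was arbitrary, $-M\subset C'M$ for some $C'\preceq1$, and so $-K\subset C'K$. We may take $E$ to be the John ellipsoid of $K\cap(-K)$.

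If $r_1\leq\ldots\leq r_n$ are the half axes of $E$, then \eqref{Idef} and \eqref{Fmass} give $I(K,o)\approx(r_1\cdots r_n)^{-1}r_1^{-\gamma}$. Since $|p|=n+\gamma$, we obtain $J(K)\approx\prod_{i=1}^n(r_i/r_1)^{\gamma/n}$, which implies \eqref{J-ecc}.
\end{proof}

The next lemma excludes the limits of the blow-up.

\begin{lemma}
\label{nonexistence}
Let $H:\R^n\to[0,\infty)$ be continuous, homogeneous of degree $\gamma$, and invariant under the translations parallel to some $e\in S^{n-1}$. Then no $M\in\KK^n$ with $o\in{\rm int}\,M$ satisfies $dV_M=H\,h_M^p\,d\HH^{n-1}$.
\end{lemma}
\begin{proof}
Suppose that $M$ is such a body. Let $h=h_M$, and let
$$
\chi(x)=\frac{\langle x,e\rangle\,\langle Dh(x),e\rangle}{h(x)},
$$
a bounded $0$-homogeneous function defined wherever $h$ is differentiable. As $S_M$ is absolutely continuous, for $\HH^{n-1}$ a.e. $y\in\partial M$ the function $h$ is differentiable at the exterior unit normal $\nu(y)$, and then $Dh(\nu(y))=y$. By the divergence theorem,
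\begin{equation}
\label{chi1}
\int_{S^{n-1}}\chi\,dV_M=\frac1n\int_{\partial M}\langle\nu(y),e\rangle\langle y,e\rangle\,d\HH^{n-1}(y)=\frac{|M|}n.
\end{equation}
On the other hand, $H$ is constant along the lines parallel to $e$. Integrating by parts along these lines gives
$$
\int_{\R^n}H\,\chi\,h\exp(-h)\,dx=\int_{\R^n}H\exp(-h)\,dx.
$$
In polar coordinates, this is $(n+\gamma)\int_{S^{n-1}}\chi Hh^p\,d\HH^{n-1}=\int_{S^{n-1}}Hh^p\,d\HH^{n-1}$. Hence $\int\chi\,dV_M=|M|/(n+\gamma)$, which contradicts \eqref{chi1} because $\gamma>0$.
\end{proof}

For $K\in\KK^n$ with $e_K=o$, we consider the probability measure
$$
d\mu_K=\frac{f\,h_K^p}{I(K,o)}\,d\HH^{n-1}
$$
on $S^{n-1}$. A body in $\KK^n_+$ satisfies $\mu_K=\overline V_K$ exactly when it is a dilate of a shrinker. We write $\|\cdot\|_{TV}$ for the total variation norm.

\begin{prop}
\label{gap}
There exist $\Lambda,\delta_0>0$ depending on $n$, $\alpha$ and $f$ such that if $K\in\KK^n$ satisfies $e_K=o$ and $J(K)>\Lambda$, then
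$$
\|\mu_K-\overline V_K\|_{TV}\geq\delta_0.
$$
\end{prop}
\begin{proof}
Otherwise there are $K_m\in\KK^n$ with $e_{K_m}=o$, $J(K_m)\to\infty$ and $\|\mu_{K_m}-\overline V_{K_m}\|_{TV}\to0$. Let $E_m$ be the ellipsoid given by Lemma~\ref{shape}. After a dilation, its shortest half axis is $1$, and then its longest half axis tends to infinity by \eqref{J-ecc}.

Let $\Psi_m$ be the positive definite matrix with $\Psi_mE_m=B^n$, and let $M_m=\Psi_mK_m$. Then $B^n\subset M_m\subset CB^n$ and $\|\Psi_m\|=1$. Passing to a subsequence, $M_m$ tends to a convex body $M\supset B^n$, and $\Psi_m$ tends to a matrix $P\neq0$ such that $Pe=o$ for some $e\in S^{n-1}$.

The measure $\mu_{K_m}$ is the normalized radial projection of $F\,dx$ restricted to $K_m^\circ=\Psi_mM_m^\circ$. Therefore $\mu_{K_m}=(\pi_{\Psi_m})_*\mu_m$, where $\mu_m$ is the probability measure on $S^{n-1}$ whose density is proportional to $F(\Psi_mx)\,h_{M_m}(x)^p$. Together with \eqref{equivariance}, this gives
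$$
\|\mu_m-\overline V_{M_m}\|_{TV}=\|\mu_{K_m}-\overline V_{K_m}\|_{TV}\to0.
$$
Now $\overline V_{M_m}$ tends weakly to $\overline V_M$, while $F(\Psi_mx)h_{M_m}(x)^p$ tends uniformly on $S^{n-1}$ to $F(Px)h_M(x)^p$, which is not identically zero. We deduce that
$$
dV_M=c\,F(Px)\,h_M^p\,d\HH^{n-1}
$$
for some $c>0$. This contradicts Lemma~\ref{nonexistence} with $H=c\,F\circ P$.
\end{proof}

\section{Proof of Theorem~\ref{dichotomy}}
\label{secDichotomy}

We first turn Proposition~\ref{gap} into a lower bound for the production of entropy.

\begin{lemma}
\label{production}
For any $K\in\KK^n$, the function $J(K(t))$ is non-decreasing on $[0,T_K)$. Moreover, there exists $\delta_1>0$ depending on $n$, $\alpha$ and $f$ such that if $J(K(t_0))>\Lambda$, then $J(K(t))\,|K(t)|^{\delta_1}$ is non-decreasing on $[t_0,T_K)$.
\end{lemma}
\begin{proof}
By continuity, it is enough to consider $t>0$, where the entropy point is a smooth function of $t$ by the implicit function theorem. We fix $t$ and translate the solution so that $e_{K(t)}=o$. We write $u$, $\mu$ and $\overline V$ for the support function and the two measures of $K(t)$, and set $\phi=(fG)^\alpha/u$. The motion of the entropy point does not contribute to the derivative of $I$, so
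$$
\frac d{dt}\log|K(t)|=-n\int\phi\,d\overline V,\qquad
\frac d{dt}\log J(K(t))=|p|\left(\int\phi\,d\mu-\int\phi\,d\overline V\right).
$$
The density $g=d\overline V/d\mu$ is a constant multiple of $u^{1-p}/(fG)=\phi^{-1/\alpha}$. Hence
$$
\frac d{dt}\log J(K(t))=\frac{|p|}n\left(\frac{\int g^{-\alpha}\,d\mu}{\int g^{1-\alpha}\,d\mu}-1\right)\left(-\frac d{dt}\log|K(t)|\right).
$$
As $\int g\,d\mu=1$, Jensen's inequality gives $\int g^{1-\alpha}\,d\mu\leq1$. In addition,
$$
g^{-\alpha}\geq1+\alpha(1-g)+\frac\alpha2(1-g)_+^2\mbox{ \ and \ }\int(1-g)_+\,d\mu=\frac12\|\mu-\overline V\|_{TV}.
$$
It follows that
$$
\frac d{dt}\log J(K(t))\geq\frac{\alpha|p|}{8n}\,\|\mu-\overline V\|_{TV}^2\left(-\frac d{dt}\log|K(t)|\right).
$$
This proves the monotonicity of $J$. The second statement follows from Proposition~\ref{gap} with $\delta_1=\alpha|p|\delta_0^2/(8n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
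Let $T=T_K$. First we assume that $J(K(t))\leq\Lambda$ for all $t\in[0,T)$. Then $\ecc K(t)\leq\Gamma$ for some $\Gamma\preceq1$ by \eqref{J-ecc}, and Lemma~\ref{lifespan} applied to $K(t)$ gives
$$
r(K(t))\approx\diam K(t)\approx(T-t)^\beta.
$$
Thus for every $t'$, a translate of $(T-t')^{-\beta}K(t')$ lies between two fixed centered balls. We apply Theorem~\ref{Andrews}~(ii) to these bodies at one fixed small time. Since the rescaled bodies contain $o$ and have bounded diameter, it follows that they stay in a compact subset of $\KK^n_+$ for large $\tau$.

In particular, $G\approx(T-t)^{-(n-1)\beta}$ on $\partial K(t)$ for $t$ close to $T$, so $K$ is of Type I. As $(n-1)\alpha\beta=1-\beta$, we also have
$$
h_{K(t)-z_K}=\int_t^T(fG)^\alpha\,dt'\succeq(T-t)^\beta\mbox{ \ on $S^{n-1}$}.
$$
Hence the rescaled support functions are bounded away from zero, and Theorem~\ref{Andrews}~(iii) completes the proof of (a).

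Next we assume that $J(K(t_0))>\Lambda$ for some $t_0$. Below, $c,C>0$ may depend on $K$. The diameter of $K(t)$ is bounded, so Lemma~\ref{lifespan} yields
$$
|K(t)|\leq C\,r(K(t))\leq C(T-t)^\beta.
$$
Combining this with Lemma~\ref{production} and \eqref{J-ecc}, we obtain
$$
\ecc K(t)\geq c\,J(K(t))^{1/\gamma}\geq c\,(T-t)^{-\delta_2},\qquad\delta_2=\beta\delta_1/\gamma.
$$
Let $\delta=\min\{2\alpha\beta\delta_2,\beta\}\leq\delta_2$. Another application of Lemma~\ref{lifespan} gives
\begin{equation}
\label{r-diam}
r(K(t))\leq C(T-t)^{\beta+\delta}\mbox{ \ and \ }\diam K(t)\geq c\,(T-t)^{\beta-\delta}.
\end{equation}
If we had $\max G\leq C(T-t)^{-(n-1)\beta-\delta}$ for $t$ close to $T$, then
$$
\diam K(t)\leq2\int_t^T\max(fG)^\alpha\,dt'\leq C(T-t)^{\beta-\alpha\delta}.
$$
This contradicts \eqref{r-diam} because $\alpha<1$, and so (b) holds.

We have shown that $K$ is of Type II if and only if $J(K(sT_K))>\Lambda$ for some $s\in[0,1)$. This is an open condition by \eqref{continuity}.
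\end{proof}

\section{Instability of the shrinkers}
\label{secInstability}

In this section, $X$ is either $C^\infty(S^{n-1})$ or, if $f$ is even, its subspace $C^\infty_e(S^{n-1})$ of even functions. In the second case, all function spaces are understood to consist of even functions.

Let $\bar u\in X$ be a shrinker, the support function of a body $M$, and let $(b^{ij})$ be the inverse of $\nabla^2\bar u+\bar u\,I$. The linearization of \eqref{rescaled} at $\bar u$ is $\partial_\tau w=\LL w$, where
$$
\LL w=\alpha\,\bar u\,b^{ij}(\nabla_{ij}w+w\,\delta_{ij})+w.
$$
The cofactor matrix $b^{ij}/G(\bar u)$ is divergence free. Hence the elliptic operator $\LL$ is self-adjoint for the scalar product
$$
(w,w')=\int_{S^{n-1}}\frac{w\,w'}{\alpha\,\bar u\,G(\bar u)}\,d\HH^{n-1}.
$$
The \emph{index of $\bar u$ in $X$} is the number of positive eigenvalues of $\LL$ on $X$, counted with multiplicity.

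\begin{lemma}
\label{index}
\mbox{ }
\begin{description}
\item{(i)} If $f\equiv1$, then every shrinker has index at least $N+n+1$ in $C^\infty(S^{n-1})$.
\item{(ii)} If $f$ is even, then every even shrinker has index at least $2$ in $C^\infty_e(S^{n-1})$.
\end{description}
\end{lemma}
\begin{proof}
For (i), we consider the following functional of a body $K\in\KK^n_+$ with support function $u>0$:
$$
\mathcal E(u)=|K|-\frac1p\int_{S^{n-1}}u^p\,d\HH^{n-1}=|K|+\int_{K^\circ}\|x\|^\gamma\,dx.
$$
Its first variation is $G(u)^{-1}-u^{p-1}$. Thus $\bar u$ is a critical point, and differentiating once more shows that the second variation at $\bar u$ is $(\LL w,w)$.

For a symmetric matrix $B$, a vector $z\in\R^n$ and small $s$, let $M_s=\exp(-sB)(M-sz)$. The derivative of its support function at $s=0$ is
$$
w_{B,z}(x)=-\langle Dh_M(x),Bx\rangle-\langle z,x\rangle,
$$
which is linear in $(B,z)$. The map $x\mapsto x/(1-s\langle z,x\rangle)$ sends $M^\circ$ onto $(M-sz)^\circ$ and has Jacobian $(1-s\langle z,x\rangle)^{-n-1}$. Therefore
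$$
\mathcal E(h_{M_s})=\exp(-s\,{\rm tr}\,B)\,|M|+\int_{M^\circ}\exp\varphi(s,x)\,dx,
$$
where
$$
\varphi(s,x)=s\,{\rm tr}\,B+\gamma\log\|\exp(sB)x\|-(n+1+\gamma)\log(1-s\langle z,x\rangle).
$$
At $s=0$, we have
$$
\partial_s^2\varphi=2\gamma\,\frac{\|Bx\|^2\|x\|^2-\langle Bx,x\rangle^2}{\|x\|^4}+(n+1+\gamma)\langle z,x\rangle^2\geq0.
$$
As $\bar u$ is a critical point of $\mathcal E$, it follows that
$$
(\LL w_{B,z},w_{B,z})=\left.\frac{d^2}{ds^2}\mathcal E(h_{M_s})\right|_{s=0}\geq({\rm tr}\,B)^2|M|+\int_{M^\circ}\partial_s^2\varphi(0,x)\,\|x\|^\gamma\,dx.
$$
Since $\gamma>0$, the right-hand side vanishes only if ${\rm tr}\,B=0$, $z=o$ and every vector is an eigenvector of $B$; that is, only if $(B,z)=(0,o)$. Hence $(\LL w,w)$ is positive definite on a space of dimension $\frac{n(n+1)}2+n=N+n+1$, and the min-max principle gives (i).

For (ii), we use the Hilbert--Brunn--Minkowski operator
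$$
\Delta_M\zeta=b^{ij}\big(\nabla_{ij}(\bar u\zeta)+\bar u\zeta\,\delta_{ij}\big)-(n-1)\zeta,
$$
which satisfies $\LL(\bar u\zeta)=\alpha\,\bar u\,\big(\Delta_M\zeta+(n-p)\zeta\big)$. The constants lie in its kernel. E.~Milman \cite{Mil24} proved that for any $o$-symmetric $M\in\KK^n_+$, the first non-zero eigenvalue of $-\Delta_M$ with an even eigenfunction is at most $2n$. As $n-p>2n$, we obtain two independent even eigenfunctions of $\LL$ with positive eigenvalues.
\end{proof}

We write $\|\cdot\|$ for the norm given by $(\cdot,\cdot)$, and $\|\cdot\|_1$ for the Sobolev $H^1$ norm. We decompose a function as $w=w_++w_-$, where $w_+$ is the orthogonal projection to the span of the eigenfunctions of $\LL$ with positive eigenvalue.

If $u$ and $u'$ solve \eqref{rescaled}, then $w=u-u'$ solves the linear equation
\begin{equation}
\label{difference}
\partial_\tau w=a^{ij}(\nabla_{ij}w+w\,\delta_{ij})+w.
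\end{equation}
Here $a^{ij}$ is the average of the coefficients of the linearized operator along the segment from $u'$ to $u$.

\begin{lemma}
\label{cone}
For each shrinker $\bar u\in X$, there exists $\varepsilon(\bar u)>0$ with the following property. If two solutions $u,u'$ of \eqref{rescaled} in $X$ stay within $C^3$ distance $\varepsilon(\bar u)$ of $\bar u$ for all $\tau\geq k$, then $w=u-u'$ satisfies $\|w_+(k)\|\leq\|w_-(k)\|$.
\end{lemma}
\begin{proof}
Let $\varepsilon=\varepsilon(\bar u)$. The constants $C$ below depend only on $\bar u$. In \eqref{difference}, $a^{ij}$ differs from $\alpha\bar u\,b^{ij}$ by at most $C\varepsilon$ in $C^1$. Thus $\partial_\tau w=\LL w+\mathcal Rw$, where an integration by parts gives
$$
|(\mathcal Rw,\zeta)|\leq C\varepsilon\|w\|_1\|\zeta\|_1.
$$
Let $\lambda_0$ be the least positive eigenvalue of $\LL$, and let $q=-(\LL w_-,w_-)\geq0$. G\aa rding's inequality gives $\|w_-\|_1^2\leq C(q+\|w_-\|^2)$, and $\|w_+\|_1\leq C\|w_+\|$ because $w_+$ lies in a finite dimensional space. Hence $D=\|w_+\|^2-\|w_-\|^2$ satisfies
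\begin{align*}
\tfrac12D'&=(\LL w_+,w_+)+q+(\mathcal Rw,w_+-w_-)\\
&\geq\lambda_0\|w_+\|^2+q-C\varepsilon\big(q+\|w_+\|^2+\|w_-\|^2\big).
\end{align*}
For small $\varepsilon$, it follows that $D'\geq\lambda_0\|w_+\|^2\geq\lambda_0D$ whenever $D\geq0$. If $D(k)>0$, then $D$ grows exponentially, which is impossible as $w$ is bounded.
\end{proof}

Let $\mathcal S_0$ be the set of bodies $K\in\KK^n_+\cap X$ of Type I with $T_K=\beta$ and $z_K=o$.

\begin{prop}
\label{cover}
Assume that every shrinker in $X$ has index at least $d$ in $X$. Then $\mathcal S_0$ is covered by countably many closed sets $Z\subset X$, each of which has a $d$-dimensional subspace $W\subset X$ and a constant $C$ such that
\begin{equation}
\label{Lipschitz}
\|\xi\|_{L^2}\leq C\,\|u-u'-\xi\|_{L^2}\mbox{ \ for all $u,u'\in Z$ and $\xi\in W$.}
\end{equation}
\end{prop}
\begin{proof}
The space $X$ is separable and metrizable. Hence there are countably many shrinkers $\bar u_j$ such that the open $C^3$ balls with centers $\bar u_j$ and radii $\varepsilon(\bar u_j)$ cover all shrinkers in $X$. For $k\in\N$, let $Z_{j,k}$ consist of the elements of $\mathcal S_0$ whose rescaled solution stays in the $j$th ball for all $\tau\geq k$. By Theorem~\ref{dichotomy}~(a), the sets $Z_{j,k}$ cover $\mathcal S_0$.

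Inequality \eqref{Lipschitz} passes to closures, and any open cover of $Z_{j,k}$ has a countable subcover. So it suffices to find, for each $u_0\in Z_{j,k}$, a neighbourhood $U$ such that \eqref{Lipschitz} holds for $Z=Z_{j,k}\cap U$. We use the norm and the decomposition that belong to $\bar u_j$.

For $u,u'\in Z_{j,k}$, let $A_{u,u'}:L^2\to L^2$ be the solution operator, from $\tau=0$ to $\tau=k$, of the equation \eqref{difference} associated with the rescaled solutions starting at $u$ and $u'$. Let $A=A_{u_0,u_0}$. By Lemma~\ref{cone},
\begin{equation}
\label{cone-at-k}
\big\|\big(A_{u,u'}(u-u')\big)_+\big\|\leq\big\|\big(A_{u,u'}(u-u')\big)_-\big\|.
\end{equation}

We need two properties of these operators. First, $A_{u,u'}\to A$ in operator norm as $u,u'\to u_0$. Indeed, the coefficients $a^{ij}$ converge in $C^1(S^{n-1})$, uniformly on $[0,k]$. Let $w$ and $\tilde w$ solve the equations defining $A$ and $A_{u,u'}$, with the same initial value. The energy estimate gives $\int_0^k\|w\|_1^2\,d\tau\leq C\|w(0)\|^2$. The function $\tilde w-w$ vanishes at $\tau=0$, and solves the second equation with a source of $H^{-1}$ norm $o(1)\|w\|_1$. The energy estimate then gives $\|\tilde w(k)-w(k)\|\leq o(1)\|w(0)\|$.

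Secondly, $A(X)$ is dense in $L^2$. Indeed, if $\zeta$ is orthogonal to $A(X)$, then the solution of the adjoint equation with value $\zeta$ at $\tau=k$ vanishes at $\tau=0$. After reversing time, this is a uniformly parabolic linear equation with smooth coefficients on a closed manifold. Backward uniqueness for such equations (Lions, Malgrange \cite{LiM60}) gives $\zeta=0$.

We choose $d$ orthonormal eigenfunctions of $\LL$ with positive eigenvalues, and approximate them by elements of $A(X)$. This provides a $d$-dimensional subspace $W\subset X$ and a constant $c>0$ such that
$$
\|(A\xi)_+\|-\|(A\xi)_-\|\geq c\,\|\xi\|\mbox{ \ for $\xi\in W$}.
$$
Let $U$ be so small that $\|A_{u,u'}-A\|\leq c/4$ for $u,u'\in Z_{j,k}\cap U$. For $\xi\in W$, we then have
$$
\|A_{u,u'}(u-u')-A\xi\|\leq\frac c4\|\xi\|+\Big(\|A\|+\frac c4\Big)\|u-u'-\xi\|.
$$
By \eqref{cone-at-k}, twice the left-hand side is at least $\|(A\xi)_+\|-\|(A\xi)_-\|\geq c\|\xi\|$. This proves \eqref{Lipschitz}.
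\end{proof}

\section{Proof of Theorems~\ref{generic} and \ref{anisotropic}~(i)}
\label{secGeneric}

\begin{proof}[Proof of Theorem~\ref{generic}]
We start with (ii). The set $\mathcal U$ is open in $X=C^\infty(S^{n-1})$, and so it is a Baire space. Let $Y$ be the set of $w\in\mathcal U$ such that $u_s+w$ is of Type I for some $s$. By Theorem~\ref{dichotomy} and the compactness of $[0,1]^m$, the set $Y$ is closed in $\mathcal U$. It remains to show that $Y$ is meagre.

Any body of Type I in $\KK^n_+$ can be moved into $\mathcal S_0$ by a translation and a dilation. By Lemma~\ref{index}~(i), Proposition~\ref{cover} applies with $d=N+n+1$. Therefore $Y$ is covered by countably many sets of the form
$$
Y_{Z,Q}=\big\{w\in\mathcal U:\ \lambda\,(u_s+w-\langle z,\cdot\rangle)\in Z\mbox{ for some }(s,\lambda,z)\in Q\big\},
$$
where $Z$ is one of the sets in Proposition~\ref{cover}, and $Q\subset[0,1]^m\times(0,\infty)\times\R^n$ is compact. Each $Y_{Z,Q}$ is closed in $\mathcal U$.

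Suppose that $Y_{Z,Q}$ has an interior point $w_0$, and let $W$ be the subspace that belongs to $Z$. For every $\xi$ in a small ball $\Omega\subset W$ centered at $0$, we choose $\theta(\xi)=(s,\lambda,z)\in Q$ such that
$$
u=\lambda\,(u_s+w_0+\xi-\langle z,\cdot\rangle)\in Z.
$$
If $\theta(\xi')=(s',\lambda',z')$ and $u'$ correspond to $\xi'\in\Omega$, then
$$
u-u'-\lambda(\xi-\xi')=\lambda\big(u_s-u_{s'}-\langle z-z',\cdot\rangle\big)+(\lambda-\lambda')\big(u_{s'}+w_0+\xi'-\langle z',\cdot\rangle\big).
$$
As $\lambda$ is bounded away from zero on $Q$, \eqref{Lipschitz} yields
$$
\|\xi-\xi'\|_{L^2}\leq C\,\|\theta(\xi)-\theta(\xi')\|.
$$
Thus $\Omega$ is a Lipschitz image of a subset of $\R^{m+n+1}$. This is impossible, since $\dim W=N+n+1>m+n+1$. Hence each $Y_{Z,Q}$ is nowhere dense, which proves (ii).

For (i), the case $m=0$ of (ii) shows that the bodies of Type II are dense in $\KK^n_+$. They are then dense in $\KK^n$, because $\KK^n_+$ is. Openness and the divergence of $\ecc K(t)$ are contained in Theorem~\ref{dichotomy}.
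\end{proof}

\begin{proof}[Proof of Theorem~\ref{anisotropic}~(i)]
If $f$ is even and $K$ is $o$-symmetric, then $K(t)$ is $o$-symmetric by uniqueness, and $z_K=o$. We repeat the previous argument with $X=C^\infty_e(S^{n-1})$ and $m=0$. No translation is needed, so the only parameter is $\lambda$, while Lemma~\ref{index}~(ii) allows us to take $\dim W=2$. Since a two-dimensional ball is not a Lipschitz image of a subset of $\R$, the bodies of Type II are dense in $\KK^n_+\cap X$. This set is dense among all $o$-symmetric convex bodies, and openness again follows from Theorem~\ref{dichotomy}.
\end{proof}

\section{Proof of Theorems~\ref{optimal} and \ref{anisotropic}~(ii)}
\label{secOptimal}

\begin{proof}[Proof of Theorem~\ref{optimal}]
We identify the traceless symmetric $n\times n$ matrices with $\R^N$. For $K\in\KK^n$, let $\sigma(K)\in\R^N$ be the traceless part of the logarithm of the covariance matrix of the uniform probability measure on $K$. The map $\sigma$ is continuous. If $\sigma(K)=0$, then $\ecc K\leq2n$ by Kannan, Lov\'asz, Simonovits \cite{KLS95}. According to \eqref{J-ecc}, there is a constant $\Lambda'$ such that
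\begin{equation}
\label{sigma-nonzero}
\sigma(K)\neq0\mbox{ \ whenever }J(K)>\Lambda'.
\end{equation}

Given $K\in\KK^n$, we may apply an element of ${\rm SL}(n)$ and assume that $\sigma(K)=0$. Then $\sigma(\exp(B)K)=2B$ for $B\in\R^N$. By \eqref{J-ecc}, there is a centered cube $Q\subset\R^N$ such that $J(\exp(B)K)>\Lambda'$ for $B\in\partial Q$.

Let $K_B$, $B\in Q$, be a continuous family that is equal to $\exp(B)K$, or uniformly close enough to it. Then $J(K_B)>\Lambda'$ for $B\in\partial Q$, and $B\mapsto\sigma(K_B)$ is homotopic to the inclusion as a map $\partial Q\to\R^N\backslash\{0\}$. We claim that some $K_B$ is of Type I.

Suppose not, and write $K_{B,s}=K_B(sT_{K_B})$, which is continuous in $(B,s)$ by \eqref{continuity}. For each $B$, the entropy $J(K_{B,s})$ is non-decreasing in $s$ and tends to infinity as $s\to1$. By compactness, there is an $s_0<1$ such that $J(K_{B,s_0})>\Lambda'$ for all $B\in Q$. Hence $B\mapsto\sigma(K_{B,s_0})$ maps $Q$ into $\R^N\backslash\{0\}$ by \eqref{sigma-nonzero}.

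On the other hand, $J(K_{B,s})>\Lambda'$ for all $B\in\partial Q$ and $s\in[0,s_0]$. So the restriction of this map to $\partial Q$ is homotopic to the inclusion in $\R^N\backslash\{0\}$, contradicting Brouwer's theorem.

The first assertion of the theorem is the case $K_B=\exp(B)K$, and the second follows by taking $K=B^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{anisotropic}~(ii)]
Let $\Delta$ be a regular simplex circumscribed about $B^n$, with exterior unit normals $v_0,\ldots,v_n$. For $K\in\KK^n$, the simplex
$$
\Delta_K=\{x\in\R^n:\,\langle x,v_i\rangle\leq h_K(v_i)\mbox{ for }i=0,\ldots,n\}
$$
is homothetic to $\Delta$. The ratio $\omega(K)=|K|/|\Delta_K|\leq1$ is continuous, and invariant under translations and dilations. We fix $\varepsilon>0$ so small that every body in the compact family
$$
\mathcal N=\{K\in\KK^n:\,\Delta_K=\Delta\mbox{ and }\omega(K)\geq1-2\varepsilon\}
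$$
contains $\frac12\Delta$.

Let $f_j$ be smooth positive functions such that $f_j\,d\HH^{n-1}$ tends weakly to the sum of the unit point masses at $v_0,\ldots,v_n$. Let $I_j$ and $J_j$ be the corresponding functionals of Section~\ref{secEstimate}. The functions $h_{K-z}^p$ with $K\in\mathcal N$ and $z\in\frac14\Delta$ are uniformly bounded and equicontinuous on $S^{n-1}$. Therefore
$$
\lim_{j\to\infty}I_j(K,z)=\sum_{i=0}^n(1-\langle z,v_i\rangle)^p,
$$
uniformly in such $K$ and $z$. The limit has the strict minimum $n+1$ at $z=o$. As $I_j(K,\cdot)$ is convex, its minimum on ${\rm int}\,K$ is attained in $\frac14\Delta$ for large $j$, and so
$$
\lim_{j\to\infty}J_j(K)=(n+1)\big(\omega(K)\,|\Delta|\big)^{|p|/n}\mbox{ \ uniformly on $\mathcal N$}.
$$
We take $f=f_j$ with $j$ so large that $J(K)>J(K')$ whenever $\omega(K)\geq1-\varepsilon$ and $\omega(K')=1-2\varepsilon$.

If $\omega(K)>1-\varepsilon$, then $\omega(K(t))$ never reaches $1-2\varepsilon$, because the entropy is non-decreasing by Lemma~\ref{production}. Thus $K(t)$ is always homothetic to a member of $\mathcal N$, and $\ecc K(t)$ is bounded. By Theorem~\ref{dichotomy}, every body in the non-empty open set $\{\omega>1-\varepsilon\}$ is of Type I.
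\end{proof}

\end{document}
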